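# Momentum distribution of a one-dimensional Fermi gas at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ground state of spinless fermions on a ring with a convex repulsion that is singular at contact, such as $g/r^s$ with $s>2$. We prove that the momentum distribution has no jump at the Fermi momentum, whatever the density and the coupling. Near $\pm k_F$ it is Hölder continuous, uniformly in the particle number, with every exponent below Haldane's value $\frac12(K+K^{-1})-1$. The parameter $K$ is fixed by the compressibility, and we show that $K<1$. No integrability or small parameter is used. The momentum distribution is written as a Fourier series in the ordering index of the particles, and its coefficients are estimated by a complex translation of the wave function.

## 1. Introduction

### 1.1. Brief overview and motivation

A Fermi liquid is recognised by the jump of its ground-state momentum distribution at the Fermi surface. In one dimension, Luttinger [1] and Mattis and Lieb [2] found a solvable model in which the interaction replaces this jump by a power law. Haldane [3] argued that this is the rule. The singular part should scale as $|k-k_F|^{(K+K^{-1})/2-1}$, and in a Galilean invariant gas $K$ should be determined by the compressibility.

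Outside exactly solvable models, the rigorous results come from the constructive renormalisation group. Anomalous decay of the fermionic two-point function was established in Ref. [4], and Haldane's relations in Refs. [5, 6]; see Ref. [7] for recent developments. These works require weak coupling. The recent free-field limit of the six-vertex model [8] is non-perturbative, but concerns the height function of an integrable system. For the dipolar gas at strong coupling, the evidence for Haldane's picture comes from Monte Carlo simulations [9]. We know of no proof that the Fermi jump vanishes at every coupling in a non-solvable model. We give one for the following class.

**Definition 1.1.** A potential $V\in C^\infty(0,\infty)$ with $V(\infty)=0$ is *admissible* if, for some $s>2$ and $1<q\le s$,
$$V''(r)\asymp r^{-s-2}+r^{-q-2},\qquad |V^{(l)}(r)|\le C_l\,r^{2-l}V''(r)\ \ (l\ge3),\qquad 2rV''(r)>3|V'(r)|. \tag{1.1}$$
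Examples are $gr^{-s}+g'r^{-q}$ with $g>0$, $g'\ge0$, which include the dipolar and van der Waals repulsions. ■

**Definition 1.2.** Let $N\ge3$ be odd, $L=N\ell$, $\rho=1/\ell$ and $k_F=\pi\rho$. Let $\Psi_F$ be the real, normalised, antisymmetric ground state on $(\mathbb R/L\mathbb Z)^N$ of
$$H=-\frac12\sum_j\partial_j^2+\frac12\sum_{i,j}{\sum_{\nu\in\mathbb Z}}'\,V(|x_i-x_j+\nu L|).$$
The prime omits $i=j$, $\nu=0$, and $H$ is the Friedrichs extension from functions vanishing near collisions. The *momentum distribution* is
$$\mathfrak n_N(k)=N\int_0^Ldy\,e^{-iky}\int\Psi_F(y,x_1,\dots,x_{N-1})\,\Psi_F(0,x_1,\dots,x_{N-1})\,dx,\qquad k\in\tfrac{2\pi}L\mathbb Z.\quad■$$

The obstacle is the sign of the integrand, which is $z^{\mathcal N(0,y)}$ with $z=-1$ and $\mathcal N$ the counting function. Riser and Kanzieper [10] identified the generating function of $\mathcal N$ with a Fourier series in the index of the *ordered* levels, and used this to compute their power spectrum. We use an off-diagonal version of that correspondence in the opposite direction. At a fixed ordering index the weight is positive and log-concave, and the only remaining phase is the analytic function $e^{-iky}$.

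### 1.2. Main results and discussion

**First result.**—In Section 2 we obtain the exact representation
$$\mathfrak n_N(k)=2\,{\rm Re}\,{\sum_{n=0}^{(N-1)/2}}{}'\,(-1)^nG_n(k),\tag{1.2}$$
in which the last term is halved. The entire function $G_n$, defined in Eq. (2.3), is the amplitude for moving one particle past exactly $n$ others.

**Second result.**—In Section 4 we show that the Luttinger parameter is well defined and differs from its free value.

**Theorem 1.3.** *For admissible $V$, the ground-state energy per particle converges as $N\to\infty$ to a twice differentiable function $E(\ell)$. For all $\ell>0$,*
$$K:=\frac{\pi}{\ell^2\sqrt{E''(\ell)}}\in(0,1).$$
*For $V=gr^{-s}$ one has $K^{-2}\ge1+\frac{3s(2s-1)}{\pi^2(s+1)}\,g\rho^{s-2}\sum_{\nu\ge1}\nu^{-s}$.*

**Third result.**—In Section 5 we bound the amplitudes in terms of the exponent
$$\alpha(k)=\frac1{2K}+\frac K2\Big(\frac k{k_F}\Big)^2 .$$

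**Theorem 1.4.** *Let $V$ be admissible and $\rho,k_0,\delta>0$. There is $n_0$ such that*
$$|G_n(k)|\le n^{-\alpha({\rm Re}\,k)+\delta}$$
*whenever $n_0\le n\le N/2$, $|{\rm Re}\,k|\le k_0$ and $|{\rm Im}\,k|\le1/(n\log n)$.*

**Fourth (central) result.**—Since $\alpha(k_F)-1=(1-K)^2/2K>0$, the series (1.2) is absolutely summable at the Fermi momentum, uniformly in $N$.

**Theorem 1.5.** *Let $V$ be admissible and $\rho>0$. Let $I$ be a compact interval and $0<\eta<\min_I\alpha-1$. Then the functions $\mathfrak n_N$, extended to real $k$ by Eq. (1.2), are bounded in the Hölder space $C^\eta(I)$ uniformly in $N$. In particular, for $0<\eta<\min\{1,(1-K)^2/2K\}$,*
$$|\mathfrak n_N(k)-\mathfrak n_N(k')|\le C|k-k'|^\eta$$
*for all odd $N$ and all $k,k'$ in a fixed neighbourhood of $k_F$ or of $-k_F$. No thermodynamic limit of $\mathfrak n_N$ has a Fermi jump.*

The exponent $\alpha(k)-1$ agrees with Haldane's prediction at every odd multiple of $k_F$.

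**Fifth result.**—The second term of $\alpha(k)$ also governs the spacings of the ordered particles. There we can prove that it is exact.

**Theorem 1.6.** *Let $\varphi_n(k)=\mathbb E\,e^{-ik(x_n-x_0)}$, where $x_n-x_0$ is the distance from a particle to its $n$-th right neighbour. As $n\to\infty$ with $N\ge2n$,*
$$\frac{\log|\varphi_n(k)|}{\log n}\le-\frac K2\Big(\frac k{k_F}\Big)^2+o(1)$$
*locally uniformly in $k\in\mathbb R$, and the left side converges to $-\frac K2(k/k_F)^2$ in Lebesgue measure on bounded intervals. Consequently, for fixed $j\ge1$, the structure factor at $2jk_F$ is at most $N^{\max(1-2j^2K,\,0)+o(1)}$.*

The last exponent is that of the quasi-Bragg peaks reported in Ref. [9].

**Remark 1.7.** We do not prove that the Hölder exponent in Theorem 1.5 is optimal. If $K<1/2$, which holds for $V=g/r^3$ once $g\rho\ge2.2$, the theorem gives continuity at every $k$. If $1/2\le K<1$, it is silent on the interval $|k|\le k_F\sqrt{2K-1}/K$, which lies strictly inside the Fermi sea. Bounded potentials, such as those of Ref. [4], are not admissible. ■

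**Remark 1.8.** Several ingredients are borrowed. The Bose–Fermi correspondence is due to Girardeau and Lenard [11], and the convexity of ground states to Brascamp and Lieb [12]. Section 3, Section 4.1 and Proposition 5.1 adapt the homogenisation of convex gradient fields [13, 14] and the identification of their stiffness with a thermodynamic Hessian [15]. We prove what we need, since those references assume uniform convexity on a lattice. The use of adapted drifts follows Refs. [16, 17]. Complex translations go back to McBryan and Spencer [18], and characteristic functions of nearly quadratic gradient fields were studied in Ref. [19]. The main new step is Proposition 5.2, where the translation carries a random adapted corrector. This gives the exact constant, which is needed when $K$ is close to $1$. ■

## 2. Momentum distribution for finite $N$

### 2.1. Preliminaries

The rescaling $V\mapsto\ell^2V(\ell\,\cdot)$ preserves admissibility and $K$. We therefore take $\ell=1$, except where $\ell$ is varied in $[1/2,2]$. Constants $C$ do not depend on $N$ or $n$, while constants $C_N$ may.

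Order the particles, set $x_{j+N}=x_j+L$, and write
$$r_j=x_{j+1}-x_j,\qquad R_{j,\nu}=x_{j+\nu}-x_j,\qquad U=\sum_{j\bmod N}\sum_{\nu\ge1}V(R_{j,\nu}).$$
Ordered configurations modulo common translations form an open simplex $\Sigma$. We integrate over it by fixing any one coordinate, and measure distances in the hyperplane $\sum x_j=0$.

For $N\ge3$ of either parity, let $\Psi=e^{-W}$ be the normalised Dirichlet ground state of $H=-\frac12\Delta+U$ on $\Sigma$, extended by zero, and let $NE_N(\ell)$ be its energy. By uniqueness, $\Psi$ is invariant under cyclic relabelling and reflection. Averages $\mathbb E$ refer to $\Psi^2$. A product of bump functions shows that $\sup_NE_N(\ell)$ is finite and tends to $0$ as $\ell\to\infty$.

By Eq. (1.1), $V$ decreases and $V\asymp r|V'|\asymp r^2V''$. Jensen's inequality gives
$$|V^{(l)}(R_{j,\nu})|\le C\nu^{-q-l}\,\frac1\nu\sum_{i=j}^{j+\nu-1}|V^{(l)}(r_i)|,\qquad l=0,1,2.\tag{2.1}$$
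This controls all sums over $\nu$ below.

We use two published facts.

(a) Marginals of log-concave densities are log-concave [12]. A positive variable with a log-concave density satisfies $\mathbb Er^l\le l!\,(\mathbb Er)^l$ [20].

(b) If $U-\kappa^2|x|^2/2$ is convex on a convex domain, then $e^{-tH}$ preserves the class of functions $e^{-\kappa|x|^2/2}\times(\text{log-concave})$, and the ground state belongs to this class. This is the Trotter formula argument of Ref. [12], Section 6.

Since $V''$ is bounded below on $(0,L]$, fact (b) applies with some $\kappa=\kappa_N>0$.

**Lemma 2.1.** *For every real $p$, $\mathbb E\,r_0^{\,p}\le C_p$.*

*Proof.* For $p>0$, use (a) and $\mathbb Er_0=\ell$.

For negative powers, add $1$ to the gap $r_0$. This maps functions on $\Sigma$ to functions on the simplex of length $L+1$, preserving norm and kinetic energy. The new potential is at most $U-V(r_0)+V(1)$. By scaling and $r|V'|\le CV$, the ground-state energy at length $L$ is at most $(1+1/L)^C$ times that at length $L+1$, so it exceeds the latter by at most $C$. Hence $V(r_0)\le H-NE_N+C$ as forms. Testing on $h(r_0)\Psi$ gives
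$$\mathbb E[h^2V(r_0)]\le\mathbb E[h'^2]+C\,\mathbb E[h^2].\tag{2.2}$$
Take $h=\max(r,\epsilon)^{-p}$ with $p>0$. As $s>2$, we have $V(r)\ge2(p^2r^{-2}+C)$ for all small $r$. Thus Eq. (2.2) bounds $\mathbb Eh^2$ independently of $\epsilon$. □

### 2.2. Master formula

For $x=(x_0,\dots,x_{N-1})$ and $x_n<y<x_{n+1}$, put $x'=(x_1,\dots,x_n,y,x_{n+1},\dots,x_{N-1})$, labelled again from $0$. Define
$$G_n(k)=\rho\int_\Sigma dx\int_{x_n}^{x_{n+1}}dy\;\Psi(x)\Psi(x')\,e^{-ik(y-x_0)}.\tag{2.3}$$

**Proposition 2.2.** *For odd $N$, Eq. (1.2) holds.*

*Proof.* Cyclic relabelling is an even permutation. Antisymmetric functions therefore correspond to cyclically invariant functions of the ordered coordinates, and $\Psi_F$ is the antisymmetric extension of $\Psi/\sqrt{L(N-1)!}$. Moving $y$ past $n$ particles produces the sign $(-1)^n$, so $\mathfrak n_N=\sum_{n=0}^{N-1}(-1)^nG_n$. Reflection gives $G_{N-1-n}(k)=\overline{G_n(k)}$ for $k\in2\pi\mathbb Z/L$. □

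Let $n\le N/2$. Given $x'$, the variable $x_0$ ranges over a gap of length $r_{-1}(x')$. So for functions $\Phi,\Phi'$ on $\Sigma$,
$$\Big(\iint|\Phi(x)\Phi'(x')|\,dx\,dy\Big)^2\le\int|\Phi|^2r_n\,\int|\Phi'|^2r_{-1}.\tag{2.4}$$

## 3. The ground state as a function of white noise

### 3.1. Basic definitions

Let $(B_j)_{j\in\mathbb Z}$ be independent two-sided Brownian motions, and let $\mathcal F_t$ be generated by their increments before time $t$. Let $\theta_t$ and $\tau$ shift a random variable in time and in the label. The ring of size $N$ uses the labels $-N/2<j\le N/2$, and $\tau_N$ shifts these cyclically. For $p<\infty$, $\tau_N^j\to\tau^j$ strongly in $L^p$.

The ground-state transform of $e^{-tH}$ is the diffusion
$$dX=b(X)\,dt+dB,\qquad b=-\partial W.$$
It never leaves $\Sigma$ and has invariant density $\Psi^2$. By (b), two solutions with the same noise approach each other at rate $\kappa$. The stationary solution is therefore an adapted function of the noise, and $r_j(t)=\tau_N^j\theta_t\,r_0(0)$.

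We have $\mathbb Eb_j^2\le2E_N\le C$. Itô's formula and Lemma 2.1 then give
$$\mathbb E\sup_{0\le t\le1}r_j(t)^{-p}\le C_p.\tag{3.1}$$
Let $\mathcal L$ be the generator and $M=\partial^2W\ge0$. Differentiating $\frac12|\partial W|^2-\frac12\Delta W=U-NE_N$ yields
$$\mathcal Lb_j=\partial_jU=\sum_\nu\big[V'(R_{j-\nu,\nu})-V'(R_{j,\nu})\big],\qquad\mathcal LM=M^2-\partial^2U.\tag{3.2}$$
Harnack's inequality and interior gradient estimates give $|b|\le C_N(\min_jr_j)^{-s/2}$. By Eq. (3.1), $b(X)-\int\partial U\,dt$ is thus a true martingale. For bounded adapted $\phi$ with a square-integrable time derivative,
$$\frac d{dt}\mathbb E\langle b,\phi\rangle=\mathbb E\langle b,\dot\phi\rangle+\mathbb E\sum_{j,\nu}V'(R_{j,\nu})(\phi_{j+\nu}-\phi_j).\tag{3.3}$$

A *cylinder variable* is a $C_c^\infty$ function of finitely many integrals $\int h\,dB_j$ with $h\in C_c^\infty(-\infty,0)$. A *corrector* is a variable
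$$\chi=\epsilon^{-1}\int_0^\epsilon\theta_{-t}\xi\,dt$$
with $\xi$ a cylinder variable and $\epsilon>0$. Both $\chi$ and its time derivative $\dot\chi=(\xi-\theta_{-\epsilon}\xi)/\epsilon$ are bounded, and $\mathbb E\dot\chi=0$. On sufficiently large rings we set $\chi_j(t)=\tau_N^j\theta_t\chi$.

### 3.2. Concentration

**Lemma 3.1.** *Fix $\nu$, a smooth function $\psi$ with $|\psi|+|\psi'|\le C(r+1/r)^C$, and a polynomial $\Xi$ in finitely many label shifts of $\chi,\dot\chi$. For deterministic bounded weights $\lambda$ with compact time support, let*
$$\Phi=\sum_{j\bmod N}\int\lambda_j(t)\,\psi(R_{j,\nu}(t))\,\tau_N^j\theta_t\Xi\;dt .$$
*Then $\|\Phi-\mathbb E\Phi\|_p\le C_p\|\lambda\|_2$ for all $p<\infty$.*

*Proof.* By approximation, assume $\psi$ has compact support. Perturb $dB$ by $\epsilon v\,dt$, with $v$ bounded, adapted and compactly supported in time. Write $\mathrm d_v$ for the derivative at $\epsilon=0$. Then $w=\mathrm d_vX$ solves $\dot w=v-Mw$.

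By Eq. (3.2), the nonnegative process $\langle w,Mw\rangle$ starts from $0$ and has drift $|v|^2-|\dot w|^2-\langle w,\partial^2U\,w\rangle$. Localisation gives
$$\mathbb E\int\sum_jV''(R_{j,\nu})(w_{j+\nu}-w_j)^2dt\le\mathbb E\int|v|^2dt .$$
Also $\sum_j\int|\mathrm d_v\tau_N^j\theta_t\Xi|^2dt\le C\int|v|^2dt$. By Cauchy–Schwarz, $|\mathrm d_v\Phi|^2\le\Theta\,\Theta'$, where $\mathbb E\Theta'\le\mathbb E\int|v|^2dt$ and
$$\Theta=C\sum_j\int\lambda_j^2\,(\psi'^2/V''+\psi^2)(R_{j,\nu})\,dt,\qquad\|\Theta\|_p\le C_p\|\lambda\|_2^2 .$$

Put $\Phi_0=\Phi-\mathbb E\Phi$. Differentiating Girsanov's formula gives $\mathbb E[\Phi_0^l\int v\,dB]=l\,\mathbb E[\Phi_0^{l-1}\mathrm d_v\Phi]$. The integrals $\int v\,dB$ are dense among centred $L^2$ functions of the ring's noise. Hence
$${\rm Var}(\Phi_0^l)\le l^2\|\Phi_0\|_{2l}^{2l-2}\|\Theta\|_l .$$
Induction over $l=1,2,4,\dots$ completes the proof. □

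Take $\psi(r)=r$, $\nu=1$ and $\Xi=1$, and note that $\|X_j(t)-X_j(0)\|_2\le C$ for $0\le t\le1$. We obtain
$$\|R_{j,m}-m\ell\|_2\le C\sqrt m,\qquad m\le N.\tag{3.4}$$

### 3.3. The limit $N\to\infty$

Put $\Gamma(r,g)=g\,[V'(r+g)-V'(r)]\ge0$.

**Lemma 3.2.** *Let $r$ be a ground-state gap, let $r+g>0$ have a log-concave law, and let $e=\mathbb E\,\Gamma(r,g)$. Then $\|g\|_{3/2}\le C(\sqrt e+e)$.*

*Proof.* By Eq. (1.1), $C\Gamma\ge V''(r)\min(g^2,r|g|)$. Thus $g^2\le C\Gamma\,(1+|g|)(1+1/r)/V''(r)$. Hölder's inequality and Lemma 2.1 give $\|g\|_{3/2}^2\le Ce(1+\|g\|_6)$. Fact (a), applied to $r+g$, gives $\|g\|_6\le C(1+\|g\|_{3/2})$. □

**Lemma 3.3.** *As $N\to\infty$, the gap $r_0(0)$ converges in every $L^p$, $p<\infty$, to a positive $\mathcal F_0$-measurable variable $r$.*

*Proof.* Compare a ring $X$ of size $N>2m$ with the ring $X'$ of size $m$ and the same $\ell$, driven by $B_1,\dots,B_m$. For $1\le j\le m$, let $w_j$ be $X_j-X_j'$ minus the mean of these $m$ differences. Set $w_j=0$ for other $j\in\mathbb Z$. By Eq. (3.4), $\|w_j\|_2\le C\sqrt m$.

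The process $\sum_j(b_j-b_j')w_j$ is stationary, so Eq. (3.2) gives
$$0=\mathbb E\sum_j\dot w_j^2+\mathbb E\sum_{j\in\mathbb Z,\,\nu\ge1}\big[V'(R_{j,\nu})-V'(R'_{j,\nu})\big](w_{j+\nu}-w_j).$$
Pairs inside $[1,m]$ contribute nonnegative terms $\Gamma$. At most $2\nu$ pairs of range $\nu$ have exactly one end inside. By Eq. (2.1), these contribute $O(\sqrt m)$ in total. Lemma 3.2 now shows that the average of $\|r_j-r_j'\|_{3/2}$ over $1\le j<m$ is $O(m^{-1/4})$.

Shift the labels in the $j$-th term by $-j$. That term becomes the distance from $r_0(0)$ to a variable that does not depend on $N$. Hence $r_0(0)$ is Cauchy in $L^{3/2}$, and Lemma 2.1 gives the rest. □

### 3.4. Effective stiffness

**Definition 3.4.** With $R_\nu=\sum_{i=0}^{\nu-1}\tau^ir$, let
$$c^2=\inf_\chi\mathcal E(\chi),\qquad\mathcal E(\chi)=\mathbb E\Big[\dot\chi^2+\sum_\nu V''(R_\nu)(\nu+\tau^\nu\chi-\chi)^2\Big],$$
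where the infimum is over correctors. ■

The choice $\chi=0$ shows that $c<\infty$. Cauchy–Schwarz gives $c^2\ge1/\mathbb E[1/V''(r)]>0$.

A *companion* of $X$ is an adapted process $dY=\tilde b\,dt+dB$ of $N$ ordered particles, on a ring of any length, whose gaps have log-concave laws at each time. For a companion, set
$$p=\tilde b-b,\qquad g_{j,\nu}=R_{j,\nu}(Y)-R_{j,\nu}(X),\qquad g_j=g_{j,1},$$
$$e_j(t)=\mathbb E\Big[p_j^2+\sum_\nu\Gamma(R_{j,\nu}(X),g_{j,\nu})\Big].$$
A bar denotes convolution on $\mathbb Z\times\mathbb R$ with the probability kernel $\pi_m(j,t)\propto e^{-(|j|+|t|)/m}$.

**Proposition 3.5.** *For each $\delta>0$ there is $m$ such that, for $N\ge m$ and every companion,*
$$\big(\overline{\mathbb Ep}\big)^2+c^2\big(\overline{\mathbb Eg}\big)^2\le(1+\delta)\,\bar e$$
*at all points $(j,t)$ where $\bar e\le1/m$.*

The proof is given in Appendix A.

## 4. The Luttinger parameter

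This section proves Theorem 1.3 and shows that $K=\pi/c$ at $\ell=1$.

### 4.1. Stiffness and compressibility

Let $P_N(\ell)=\sum_\nu\nu\,\mathbb E|V'(R_{0,\nu})|$. By Lemma 3.3, $P_N$ converges pointwise to a function $P$.

Let $Y$ be the stationary diffusion with the same noise as $X$, spacing $\ell+h$, and an admissible potential $\tilde V$. Let $w_j$ be $Y_j-X_j-jh$ minus its mean over a period. Equation (3.3) with $\phi=w$ gives
$$\mathbb Eb_0p_0=-hP_N(\ell)-\sum_\nu\mathbb E\,V'(R_{0,\nu})g_{0,\nu}.$$
The kinetic energy per particle is $\frac12\mathbb Eb_0^2$, and $\frac12\tilde b_0^2\ge\frac12b_0^2+b_0p_0$. Therefore
$$\tilde E_N(\ell+h)-E_N(\ell)+hP_N(\ell)\ge\sum_\nu\mathbb E\inf_{g>-R}\big[\tilde V(R+g)-V(R)-V'(R)g\big]_{R=R_{0,\nu}}.\tag{4.1}$$
For $\tilde V=V$ the right side vanishes, so $E_N$ is convex with subgradient $-P_N$. It follows that $E_N(\ell)=\int_\ell^\infty P_N$ converges to $E(\ell)=\int_\ell^\infty P$.

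Keep $\tilde V=V$ and take $\ell=1$. Then $Y$ is a companion with $e_j(t)\equiv e$ and $\mathbb Eg_j=h$. Let $a_\nu$ be the mean of $V''$ between $R_{0,\nu}(X)$ and $R_{0,\nu}(Y)$. Subtract Eq. (3.3) for $X$ from the same equation for $Y$. The choices $\phi=w$ and $\phi=\chi$ give, respectively, the two equalities
$$\frac eh=P_N(1)-P_N(1+h)=\mathbb E\Big[p_0\dot\chi_0+\sum_\nu a_\nu g_{0,\nu}(\nu+\chi_\nu-\chi_0)\Big].$$
By Cauchy–Schwarz,
$$e/h^2\le\mathbb E\Big[\dot\chi^2+\sum_\nu a_\nu(\nu+\chi_\nu-\chi_0)^2\Big].$$
The right side is bounded, so $\|g_j\|_{3/2}=O(h)$. By Lemmas 2.1 and 3.3, it tends to $\mathcal E(\chi)$ as $N\to\infty$ and $h\to0$. Hence $\limsup e/h^2\le c^2$. Proposition 3.5 gives $\liminf e/h^2\ge c^2$.

Thus $P'(1)=-c^2$. By scaling, $P$ is differentiable everywhere, and $E''(1)=c^2$.

### 4.2. The inequality $K<1$

Take $\tilde V(r)=(1+\epsilon)^2V((1+\epsilon)r)$, so that $\tilde E(1)=(1+\epsilon)^2E(1+\epsilon)$. Apply Eq. (4.1) with $h=0$. By Eq. (1.1), the infimum is attained at $g=O(\epsilon R)$. Uniformly in $R$, it equals
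$$\epsilon(2V+RV')+\frac{\epsilon^2}2\Big[2V+4RV'+R^2V''-\frac{(3V'+RV'')^2}{V''}\Big]+O(|\epsilon|^3V).$$
Let $N\to\infty$ and write $[\![\psi]\!]=\sum_\nu\mathbb E\psi(R_\nu)$. Both signs of $\epsilon$ are allowed, so the first-order terms agree:
$$2E+E'=[\![2V+RV']\!].$$
The second-order terms give
$$2E+4E'+E''\ge[\![2V-2RV'-9V'^2/V'']\!].$$
Eliminating $E'$,
$$E''\ge6\big(E-[\![V]\!]\big)+\big[\!\big[\,6R|V'|-9V'^2/V''\,\big]\!\big].\tag{4.2}$$
The kinetic energy $E-[\![V]\!]$ is at least its free-fermion value $\pi^2/6$. The last term is positive by Eq. (1.1). Hence $E''>\pi^2$, that is, $K<1$.

For $V=gr^{-s}$ the last term equals $\frac{3s(2s-1)}{s+1}[\![V]\!]$, and Jensen's inequality gives $[\![V]\!]\ge g\sum\nu^{-s}$. This completes the proof of Theorem 1.3. □

## 5. Momentum distribution for large $N$

On $N$-periodic vectors, let $\nabla u_j=u_{j+1}-u_j$ and $D=(\nabla^*\nabla)^{1/2}$. The symbol of $D$ is $2|\sin(\omega/2)|$. We write $|u|$ for the Euclidean norm over a period.

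### 5.1. Real exponential moments

For $\sum f_j=0$, put $F=\langle f,x\rangle$, $\Lambda(f)=\log\mathbb Ee^{F-\mathbb EF}$ and $\sigma^2(f)=\langle f,(2cD)^{-1}f\rangle$.

**Proposition 5.1.** *One has $\Lambda(f)\le C(1+|f|)\sigma^2(f)$. Moreover, for each $\delta>0$ there is $\epsilon>0$ such that $|f|\le\epsilon$ and $N\ge1/\epsilon$ imply*
$$\Lambda(f)\le\tfrac12(1+\delta)\sigma^2(f)+1 .$$

*Proof.* (i) Tilt the stationary path law by $e^{F(X(0))}$. For $t<0$ the new drift is $\tilde b=\partial\log\big(e^{tH}e^F\Psi\big)$, and for $t\ge0$ it is $b$. By (b), these drifts are contracting and the one-time laws are log-concave. The tilted process can therefore be realised as a companion $Y$.

Contraction gives $|\tilde b(t,x)-b(x)|\le|f|e^{-\kappa|t|}$. So $w=Y-X$, normalised to have zero sum, decays exponentially as $t\to\pm\infty$. Differentiating the heat equation shows that $\tilde b(t,Y)$ has drift $\partial U(Y)$ for $t\ne0$. It jumps by $-f$ at $t=0$. The tilt is bounded at fixed $N$, so Eq. (3.3) also holds for $Y$ on each half-line. Subtracting the two equations with $\phi=w$ and integrating,
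$$Q:=\sum_j\int e_j(t)\,dt=\langle f,\mathbb Ew(0)\rangle=\frac d{d\lambda}\Lambda(\lambda f)\Big|_{\lambda=1}.$$
For $a>0$, the function $u=(2aD)^{-1}e^{-aD|t|}f$ solves $-\ddot u+a^2D^2u=f\delta(t)$. Hence
$$Q=\sum_j\int\big(\dot u_j\,\mathbb Ep_j+a^2\nabla u_j\,\mathbb Eg_j\big)dt.\tag{5.1}$$
Both $\dot u$ and $a\nabla u$ are bounded by $|f|/2$ and have squared $L^2$ norm $c\sigma^2/2a$.

(ii) For $a\le1$, Lemma 3.2 and Eq. (5.1) give $Q\le C\sigma\sqrt{Q/a}+Ca|f|Q$. Take $a=1/(1+2C|f|)$ to get $Q\le C(1+|f|)\sigma^2$.

(iii) Now take $a=c$, and $m$ from Proposition 3.5. In Fourier variables, $\dot u$ and $\nabla u$ are bounded multiples of $e^{-cD|t|}\hat f$, with a factor ${\rm sgn}\,t$ in the first case. A shift by $(j,t)$ changes them by at most $C(|j|+|t|)^{1/2}|f|$ in $L^2$. We may thus replace $\mathbb Ep,\mathbb Eg$ in Eq. (5.1) by their barred versions, at a cost $C_m|f|(\sqrt Q+Q)$.

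Where $\bar e\le1/m$, use Proposition 3.5 and Cauchy–Schwarz. Elsewhere, Lemma 3.2 gives $|\overline{\mathbb Ep}|+|\overline{\mathbb Eg}|\le C_m\bar e$. Altogether,
$$Q\le\big(\sqrt{1+\delta}\,\sigma+C_m|f|\big)\sqrt Q+C_m|f|\,Q .$$

Apply the bounds in (ii) and (iii) to $\lambda f$, integrate over $0<\lambda<1$ against $d\lambda/\lambda$, and rename $\delta$. □

### 5.2. Complex translations of the wave function

The function $\zeta\mapsto\Psi(x+\zeta u)$ has compact support, so it cannot be continued analytically. We construct an approximate continuation. A quantity is called *negligible* if it is $O(n^{-A})$ for every $A$, uniformly in $N$ and $u$.

**Proposition 5.2.** *Fix $\beta,\delta,A,Z,C_0>0$. Let $n$ be large enough, $N\ge n$, and let $u\in\mathbb R^N$ satisfy*
$$|\nabla u|\le n^{-\beta},\qquad\mathcal Q_0:=c\langle u,Du\rangle\le C_0\log n .$$
*There are functions $\Psi_\zeta$ on $\Sigma$, extended by zero and holomorphic in $\zeta=\zeta_1+i\zeta_2$ for $|\zeta|\le Z$, such that*
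$$|\Psi_\zeta(x)|\le n^\delta e^{\zeta_2^2\mathcal Q_0/2}\,\Psi(x+\zeta_1u),\tag{5.2}$$
$$\|\Psi_\zeta-\Psi(\cdot+\zeta u)\|_{L^2}\le n^{-A}\quad\text{for real }\zeta.\tag{5.3}$$

*Proof.* (i) *The shift.* We may assume $\sum u_j=0$. The extension $u(t)=e^{-cDt}u$ satisfies $|\dot u(t)|=c|\nabla u(t)|\le cn^{-\beta}$ and
$$\int_0^\infty|\dot u|^2=c^2\int_0^\infty|\nabla u|^2=\frac{\mathcal Q_0}2,\qquad\int_0^\infty\big(|\nabla\dot u|^2+|\nabla^2u|^2\big)\le Cn^{-2\beta}.\tag{5.4}$$
Choose a corrector with $\mathcal E(\chi)$ close to $c^2$. It depends only on the noise in some time window $[-t_0,0]$. Choose $T>t_0+2$ with $|u(T-1)|\le n^{-\beta}$. On $[0,T]$, set
$$\phi_j(t)=\min(1,T-t)\,u_j(t)+\min\big(1,(t-t_0)_+,T-t\big)\,\chi_j(t)\nabla u_j(t).$$
Then $\phi(0)=u$ and $\phi(T)=0$. For every realisation of the noise,
$$\int|\dot\phi|^2dt\le C\log n,\qquad|\nabla\phi_j|\le\gamma_j:=C(|\nabla u_j|+|\nabla u_{j+1}|).$$

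(ii) *Its energy.* Consider the random variable
$$\mathcal Q=\int_0^T\sum_j\Big[\dot\phi_j^2+\sum_\nu V''(R_{j,\nu})(\phi_{j+\nu}-\phi_j)^2\Big]dt .$$
By Eq. (2.1), the terms with $\nu>\nu_0$ contribute at most
$$\mathcal R_{\nu_0}=\sum_j\int_0^T\lambda_jV''(r_j)\,dt,\qquad\lambda_j=C\sum_{\nu>\nu_0}\nu^{-q-1}\sum_{|i-j|<\nu}\gamma_i^2 .$$
Here $\|\lambda\|_1\le C(1+\nu_0)^{1-q}\log n$ and $\|\lambda\|_2^2\le Cn^{-2\beta}\log n$.

In the remaining terms, replace $\dot\phi_j$ by $\dot u_j+\dot\chi_j\nabla u_j$, and $\phi_{j+\nu}-\phi_j$ by $(\nu+\chi_{j+\nu}-\chi_j)\nabla u_j$. By Eq. (5.4), the errors are dominated by deterministic functions of $L^2$ norm $O(n^{-\beta})$. Their energy is therefore $O(n^{-2\beta})$ in every $L^p$.

After the replacement, the mean is at most $\frac12\mathcal Q_0\big(1+\mathcal E(\chi)/c^2+o(1)\big)$, by Lemma 3.3. By Lemma 3.1, the fluctuations of this main part and of $\mathcal R_{\nu_0}$ are $O(n^{-\beta}\sqrt{\log n})$ in every $L^p$. Choosing first $\chi$ and then $\nu_0$, we find that the event
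$$\mathcal T=\{\mathcal Q\le\mathcal Q_0+\delta Z^{-2}\log n\}$$
fails with negligible probability.

(iii) *Good paths.* Let $\mathcal G(a)$ be the set of paths in $\Sigma$ such that $\mathcal R_0\le a\log n$ and $\gamma_j(t)\le an^{-\beta/2}r_j(t)$ for all $j$ and $t\le T$. Equation (5.4) gives
$$\sum_j\sum_{i\ge0}\sup_{[i,i+1]}\gamma_j^2\le C\log n .$$
By Eq. (3.1) and a union bound, the second condition fails with probability at most $C_pn^{p\beta/2-(p-2)\beta}\log n$. So for a large constant $a_0$, the complement of $\mathcal G(a_0)$ has negligible probability.

Until further notice let $\zeta$ be real, with $|\zeta|\le2Z+2$. The bound $\gamma_j$ is deterministic. Hence, if $X+\zeta\phi\in\mathcal G(a_0)$, the gaps of $X$ and of $X+\zeta\phi$ agree within a factor $2$. Then $X\in\mathcal G:=\mathcal G(a_1)$ for a suitable constant $a_1$.

(iv) *Change of variables.* On $\mathcal G$, both $X$ and $X+\zeta\phi$ stay in $\Sigma$, and $\mathcal Q\le C\log n$. Define there
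$$\mathcal S(\zeta)=\zeta\int\dot\phi\,dX+\frac{\zeta^2}2\int|\dot\phi|^2dt+\int\big[U(X+\zeta\phi)-U(X)\big]dt .$$
Since $dB=dX-b(X)\,dt$, the shift $\phi$ is a non-anticipating functional of the path $X$ on $[0,T]$. Extend it to paths that leave $\Sigma$ by freezing the $\chi_j$ at the exit time.

Let $X$ be a Brownian motion started at $x$, and weight its law by the exponential of minus the first two terms of $\mathcal S$. By Girsanov's theorem, $X+\zeta\phi$ is then a Brownian motion started at $x+\zeta u$. Insert this into the Feynman–Kac formula for $\Psi(x+\zeta u)$, and use $\phi(T)=0$ and step (iii). We obtain
$$\Psi(x+\zeta u)\,\mathbb P_{x+\zeta u}\big(\mathcal G(a_0)\big)\le\Psi(x)\,\mathbb E_x\big[e^{-\mathcal S(\zeta)};\mathcal G\big]\le\Psi(x+\zeta u),\tag{5.5}$$
where $\mathbb P_x$ is the law of the ground-state diffusion started at $x$. For $x\notin\Sigma$ the first two expressions vanish.

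(v) *Continuation.* Let $\mathcal S_l$ be the Taylor polynomial of $\mathcal S$ of degree $l\ge2$. On $\mathcal G$ we have $|\phi_{j+\nu}-\phi_j|\le a_1n^{-\beta/2}R_{j,\nu}$. By Eq. (1.1),
$$\mathcal S_l(\zeta)=\zeta\mathcal S'(0)+\tfrac12\zeta^2\mathcal Q+o(1),\qquad|\mathcal S(\zeta)-\mathcal S_l(\zeta)|\le C_ln^{-(l-1)\beta/2}\log n .\tag{5.6}$$
The first relation holds for bounded complex $\zeta$, and the second for real $\zeta$. Define
$$\Psi_\zeta(x)=\Psi(x)\,\mathbb E_x\big[e^{-\mathcal S_l(\zeta)};\mathcal G\cap\mathcal T\big].$$
As $\mathcal S'(0)$ is real, ${\rm Re}\,\mathcal S_l(\zeta)=\mathcal S(\zeta_1)-\frac12\zeta_2^2\mathcal Q+o(1)$. Together with Eq. (5.5), this proves Eq. (5.2). Holomorphy follows by dominated convergence.

For real $\zeta$, Eq. (5.5) shows that its middle term differs from $\Psi(\cdot+\zeta u)$ by a function of negligible $L^2$ norm. Next, $e^{-2\mathcal S(\zeta)}\le n^Ce^{-\mathcal S(2\zeta)}$ on $\mathcal G$, by Eq. (5.6). Cauchy–Schwarz and Eq. (5.5) at $2\zeta$ give
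$$\int\Psi^2\,\mathbb E_x\big[e^{-\mathcal S(\zeta)};\mathcal G\setminus\mathcal T\big]^2dx\le n^C\int\Psi(x)\Psi(x+2\zeta u)\,\mathbb P_x(\mathcal T^c)\,dx\le n^C\,\mathbb P(\mathcal T^c)^{1/2}.$$
This is negligible. Taking $l$ large in Eq. (5.6) proves Eq. (5.3). □

### 5.3. Proof of Theorems 1.4 and 1.5

Let $d=\delta_n-\delta_0$ be the difference of two unit vectors. For $1\le m\le2n\le N$,
$$\langle d,D^{-1}e^{-mD}d\rangle=\frac2\pi\log\frac nm+O(1),\qquad|e^{-mD}d|^2\le\frac Cm.\tag{5.7}$$
Indeed, replacing the symbol of $D$ by $|\omega|$ and summing over all nonzero $\omega\in2\pi\mathbb Z/N$ costs $O(1)$ in the first expression. The resulting series equals
$$\frac2\pi\log\frac{|1-e^{2\pi(in-m)/N}|}{1-e^{-2\pi m/N}} .$$
The second bound follows from Parseval's identity.

**Proof of Theorem 1.4.**—Fix a small $\beta>0$. Put $m=n^{3\beta}$ and $\mathsf L=\log(n/m)$. In Eq. (2.3),
$$|e^{-ik(y-x_0)}|\le\Omega(x):=e^{R_{0,n+1}/(n\log n)} .$$
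By fact (a), every moment of $\Omega$ stays bounded as $n\to\infty$.

(i) *The modulus.* Let $G_n^+=\iint\Psi(x)\Psi(x')\Omega(x)\,dx\,dy$. Start from the vector $cDe^{-mD}\mathbf 1_{[1,n]}$ and transfer its entry at label $0$ to label $N-1$. Call the result $f$, and put
$$f'=(f_1,\dots,f_n,0,f_{n+1},\dots,f_{N-1}).$$
Then $\langle f,x\rangle=\langle f',x'\rangle$.

Both vectors have norm $O(m^{-1/2})$. Both differ from the starting vector by $\nabla^*$ of a vector of norm $O(m^{-1/2})$, which changes $\sigma$ by $O(m^{-1/2})$. Equation (5.7) therefore gives
$$\sigma^2(f),\ \sigma^2(f')=\frac c\pi\mathsf L+O(1),\qquad\mathbb E\langle f-f',x\rangle=\sum_{j=1}^nf_j=\frac{2c}\pi\mathsf L+O(1).$$
Insert $1=e^{-\langle f,x\rangle/2}e^{\langle f',x'\rangle/2}$ into $G_n^+$ and apply Eq. (2.4). Remove the factors $r_n\Omega^2$ and $r_{-1}$ by Hölder's inequality, with an exponent $p$ close to $1$ on the exponentials:
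$$G_n^+\le C_p\exp\Big(-\frac c\pi\mathsf L+\frac{\Lambda(-pf)+\Lambda(pf')}{2p}\Big).$$
Proposition 5.1 and $c/2\pi=1/2K$ give
$$G_n^+\le n^{o(1)}e^{-\mathsf L/2K}.\tag{5.8}$$

(ii) *The phase.* Let
$$u=(2cD)^{-1}e^{-mD}d,\qquad u'=(u_1,\dots,u_n,u_n,u_{n+1},\dots,u_{N-1}).$$
The translation $(x,y)\mapsto(x,y)+\zeta(u,u_n)$ moves $x'$ by $\zeta u'$. It moves $y-x_0$ by $\zeta\Delta_n$, where
$$\Delta_n=u_n-u_0=\frac{\mathsf L}{\pi c}+O(1).$$
Since $|u'-u|\le|\nabla u|=O(m^{-1/2})$, Proposition 5.2 applies to both $u$ and $u'$, with $\mathcal Q_0=\Delta_n/2+O(1)$. Take $Z=2k_0$ and $\delta=\beta$ there, and call the two families $\Psi_\zeta$ and $\Psi'_\zeta$. Consider the holomorphic function
$$\mathcal H(\zeta)=e^{-ik\zeta\Delta_n}\iint\Psi_\zeta(x)\Psi'_\zeta(x')\,e^{-ik(y-x_0)}\,dx\,dy .$$
All wave functions vanish off $\Sigma$, so we may integrate over all $(x,y)$ modulo common translations. For real $\zeta$, undoing the translation gives
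$$\mathcal H(\zeta)=\iint\Psi_\zeta(x-\zeta u)\Psi'_\zeta(x'-\zeta u')\,e^{-ik(y-x_0)}\,dx\,dy .$$
The error $\Phi=\Psi_\zeta(\cdot-\zeta u)-\Psi$ satisfies $|\Phi|\le2n^\beta\Psi$ and $\|\Phi\|\le n^{-A}$. Hence $\int|\Phi|^2r_n\Omega^2\le Cn^{\beta-A}$, and likewise for the second factor. By Eq. (2.4),
$$|\mathcal H(\zeta)-G_n(k)|\le n^{1-A/2},\qquad-Z\le\zeta\le Z .$$
On the whole disc $|\zeta|\le Z$, Eq. (5.2) bounds the same difference by $n^C$, with $C$ independent of $A$.

We now use the two-constants theorem. If a holomorphic function is bounded by $M_1$ on a disc and by $M_0\le M_1$ on a diameter, it is bounded by $M_0^\vartheta M_1^{1-\vartheta}$ on the concentric disc of half the radius, where $\vartheta>0$ is absolute. For $A$ large, $\mathcal H(\zeta)-G_n(k)$ is thus smaller than any prescribed power of $n$ at $\zeta=-ik_1$, where $k_1={\rm Re}\,k$. At that point Eq. (5.2) gives
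$$|\mathcal H(-ik_1)|\le Cn^{2\beta}\,e^{-k_1^2\Delta_n}\,e^{k_1^2\Delta_n/2}\,G_n^+ .$$
Finally, $k_1^2/2\pi c=\frac K2(k_1/k_F)^2$. By Eq. (5.8), the right side is at most $n^{2\beta+o(1)}e^{-\alpha(k_1)\mathsf L}$. Since $\mathsf L=(1-3\beta)\log n$, a small enough $\beta$ completes the proof. □

**Proof of Theorem 1.5.**—Cauchy's estimate on discs of radius $1/(n\log n)$ turns Theorem 1.4 into
$$\|G_n\|_{C^l(I)}\le Cn^{l-\min_I\alpha+2\delta},\qquad l=0,1,2,\dots,$$
for all large $n$. Interpolation gives the same bound with $l$ replaced by $\eta$. This is summable in $n$ when $\delta$ is small. For each of the finitely many remaining $n$, Eq. (2.4) and Lemma 2.1 bound every derivative of $G_n$ on $\mathbb R$, uniformly in $N$.

Equation (1.2) now gives the first assertion. The second follows because $\alpha$ is continuous and $\alpha(\pm k_F)=1+(1-K)^2/2K$, which exceeds $1$ by Theorem 1.3. □

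### 5.4. Proof of Theorem 1.6

For bounded real $k_2$, split $k_2d=k_2e^{-mD}d+k_2(1-e^{-mD})d$, where $m$ is a large constant. The first vector has small norm, and the second has $\sigma^2\le C_m$. Hölder's inequality, Eq. (5.7) and the two bounds of Proposition 5.1 give
$$\mathbb E\,e^{k_2(x_n-x_0-n)}\le n^{k_2^2/2\pi c+o(1)}.\tag{5.9}$$

Now let $k=k_1+ik_2$ range over a disc. Repeat step (ii) of Section 5.3, with the same $u$ and with
$$\mathcal H(\zeta)=e^{-ik\zeta\Delta_n}\int\Psi_\zeta(x)^2\,e^{-ik(x_n-x_0-n)}\,dx .$$
By Eq. (5.9), the exponential weight changes the error terms only by a power of $n$ independent of $A$. We obtain
$$|e^{ikn}\varphi_n(k)|\le n^{(k_2^2-k_1^2)/2\pi c+o(1)} .$$
So the entire function $\mathcal A_n(k)=e^{ikn}\varphi_n(k)\,n^{k^2/2\pi c}$ satisfies $\mathcal A_n(0)=1$ and $\log|\mathcal A_n|\le o(\log n)$ on every disc. This contains the upper bound.

For the lower bound we use Cartan's estimate ([21], Lecture 11). If $\mathcal A$ is entire and $\mathcal A(0)=1$, then
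$$\log|\mathcal A(k)|\ge-C_\epsilon\max_{|k'|\le2ek_0}\log|\mathcal A(k')|$$
for $|k|\le k_0$, outside discs whose radii sum to at most $\epsilon k_0$. Hence $\log|\mathcal A_n|/\log n\to0$ in measure on $[-k_0,k_0]$.

Finally, for odd $N$ and $k\in2\pi\mathbb Z/L$, the structure factor is
$$\frac1N\,\mathbb E\Big|\sum_je^{-ikx_j}\Big|^2=1+2\,{\rm Re}\sum_{n=1}^{(N-1)/2}\varphi_n(k).$$
Summing the upper bound at $k=2jk_F$ proves the last assertion. □

## Appendix A. Proof of Proposition 3.5

Call a pair of $\mathcal F_0$-measurable variables $(p,g)\in L^2\times L^{3/2}$ *closed* if
$$\theta_tg-g=\int_0^t\theta_{t'}(\tau p-p)\,dt'\quad\text{for all }t.$$
Write $g^{(\nu)}=\sum_{i=0}^{\nu-1}\tau^ig$.

**Lemma A.1.** *Every closed pair satisfies*
$$\mathbb E\Big[p^2+\sum_\nu V''(R_\nu)\big(g^{(\nu)}\big)^2\Big]\ge(\mathbb Ep)^2+c^2(\mathbb Eg)^2 .$$

*Proof.* We may assume that the left side is finite, $\mathbb Ep=0$ and $\mathbb Eg=1$. Let $S_i=g^{(i)}-i$ and $T_m(y)=m\tanh(y/m)$. Define the bounded variable
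$$\chi^m=-\frac1m\sum_{i=1}^mT_m(S_i).$$
The shift $\tau$ is ergodic. Hence $\max_{i\le2m}|S_i|/m\to0$ almost surely, and $m^{-1}\sum_{i=1}^m\tau^ip\to0$ in $L^2$. By closedness,
$$\dot\chi^m=\frac1m\sum_{i=1}^mT_m'(S_i)(p-\tau^ip)\longrightarrow p\quad\text{in }L^2 .$$
Since $\tau^\nu S_i=S_{i+\nu}-S_\nu$, the difference $\tau^\nu\chi^m-\chi^m$ equals
$$\frac1m\sum_{i=1}^m\big[T_m(S_i)-T_m(S_i-S_\nu)\big]$$
plus at most $2\nu$ boundary terms. Each of these is bounded by $1$ and tends to $0$. So $\nu+\tau^\nu\chi^m-\chi^m$ tends to $g^{(\nu)}$ almost surely and is bounded by $|g^{(\nu)}|+4\nu$. Dominated convergence shows that $\mathcal E(\chi^m)$ tends to the left side of the lemma.

It remains to see that $\mathcal E(\chi^m)\ge c^2$. Replace $\chi^m$ by $\epsilon^{-1}\int_0^\epsilon\theta_{-t}\chi^m\,dt$ with $\epsilon$ small. Inside this integral, approximate $\chi^m$ boundedly by cylinder variables. Both steps change $\mathcal E$ arbitrarily little, and the result is a corrector. □

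**Proof of Proposition 3.5.**—Suppose the claim fails for every $m$, for some $N\ge m$ and some companion. After a shift, it fails at $(0,0)$. Put $h^2=\bar e(0,0)\in(0,1/m]$ and
$$p^m_i(t)=\frac1h\sum_j\int\pi_m(j,t')\,\tau_N^{-j}\theta_{-t'}\,p_{i+j}(t+t')\,dt' .$$
Define $g_i^m(t)$ in the same way. These variables are $\mathcal F_t$-measurable, and $\dot g^m_i=p^m_{i+1}-p^m_i$.

By Jensen's inequality and Lemma 3.2, $(p_0^m(0),g_0^m(0))$ is bounded in $L^2\times L^{3/2}$. Pass to a subsequence with weak limit $(p,g)$. By assumption,
$$(\mathbb Ep)^2+c^2(\mathbb Eg)^2\ge1+\delta.\tag{A.1}$$
A fixed shift changes $\pi_m$ by a factor $1+O(1/m)$. Hence $(p_i^m(t),g_i^m(t))$ converges weakly to $\tau^i\theta_t(p,g)$, and $(p,g)$ is closed.

Fix $\lambda>1$. For $R$ in a compact subset of $(0,\infty)$, bounded $\xi$ and small $h$, all $y>-R$ satisfy
$$\Gamma(R,y)\ge V''(R)\,(2h\xi y-\lambda h^2\xi^2).\tag{A.2}$$
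Indeed, $\Gamma\ge V''(R)y^2/\lambda$ when $|y|\le\sqrt h$, and $\Gamma\ge C^{-1}\sqrt h\,|y|$ otherwise. Since $\Gamma\ge0$, we may multiply the right side of Eq. (A.2) by a continuous, compactly supported cutoff $0\le\psi(R)\le1$.

Apply this with $R=R_{0,\nu}(0)$, $y=\tau_N^{-j}\theta_{-t}\,g_{j,\nu}(t)$, and bounded random variables $\xi_\nu$ for $\nu\le\nu_0$. Average against $\pi_m$, divide by $h^2$ and pass to the limit using Lemma 3.3. The result is
$$1\ge\mathbb Ep^2+\sum_{\nu\le\nu_0}\mathbb E\big[\psi(R_\nu)V''(R_\nu)\big(2\xi_\nu g^{(\nu)}-\lambda\xi_\nu^2\big)\big].$$
Let $\lambda\downarrow1$, take $\xi_\nu$ to be truncations of $g^{(\nu)}$, and remove all cutoffs by monotone convergence. The left side of Lemma A.1 is then at most $1$. This contradicts Eq. (A.1). □
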